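\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\pd}{pdim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ld}{\Lambda}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bP}{\mathbf{P}}

\begin{document}
\title{The strong no loop conjecture is true exactly\\ over separably closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
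Let $D$ be a finite dimensional division algebra over a field $k$. We show that a finite dimensional $D$-bimodule occurs as $\Ext^1(S,S)$, for a simple module $S$ of finite projective dimension with $\End(S)=D$ over a finite dimensional $k$-algebra, if and only if none of its non-zero elements commutes with $D$. The algebra can then be chosen of finite global dimension. Hence the no loop conjecture and the strong no loop conjecture hold over $k$ precisely when $k$ is separably closed. In particular, both are false for Artin algebras. We also disprove the extension conjecture over every field, including the algebraically closed ones.
\end{abstract}

\section{Introduction}
Let $\Ld$ be an Artin algebra and $S$ a simple $\Ld$-module. Modules are right modules unless we say otherwise. The letter $k$ denotes an arbitrary field, which acts centrally on all bimodules.

Suppose that $\Ext^1_{\Ld}(S,S)\neq0$, so that the quiver of $\Ld$ has a loop at $S$. Three conjectures of increasing strength concern this situation. The \textbf{no loop conjecture} predicts that $\Ld$ has infinite global dimension. The \textbf{strong no loop conjecture}, due to Zacharia \cite[Conjecture (7)]{ARS95}, predicts that $\pd_{\Ld}S=\infty$. The \textbf{extension conjecture} \cite{LM04,ILP11} predicts that $\Ext^i_{\Ld}(S,S)\neq0$ for infinitely many $i$.

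Earlier work establishes
\begin{itemize}
\item the absence of loops in global dimension two, by Green, Gustafson, Zacharia \cite{GGZ85},
\item the no loop conjecture over algebraically closed fields, by Lenzing \cite{Len69} and Igusa \cite{Igu90},
\item the strong no loop conjecture for artinian rings with at most two simple modules which are graded by the radical and have Loewy length at most four, by Jensen \cite{Jen05},
\item the strong no loop conjecture for mild algebras over algebraically closed fields, by Skorodumov \cite{Sko10},
\item the strong no loop conjecture for all finite dimensional algebras over algebraically closed fields, by Igusa, Liu, Paquette \cite{ILP11},
\item the extension conjecture for monomial and for special biserial algebras \cite{GSZ01,LM04}.
\end{itemize}
The result closest to ours is \cite[Theorem 2.1]{ILP11}. It proves the strong no loop conjecture for $S=e\Ld/eJ$ whenever $\Ld$ is a basic Artin algebra with radical $J$ and $e\Ld e/eJ^2e$ is commutative.

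We determine all loops that a simple module of finite projective dimension can have. The group $\Ext^1_{\Ld}(S,S)$ is a bimodule over the division algebra $D=\End_{\Ld}(S)$. Call an element $\xi$ of a $D$-bimodule \textbf{central} if $d\xi=\xi d$ for all $d\in D$. We say that $S$ has \textbf{type} $(D,E)$ if $\End_{\Ld}(S)\cong D$ and, under this identification, $\Ext^1_{\Ld}(S,S)\cong E$ as bimodules.

\begin{theorem}\label{main}
Let $D$ be a finite dimensional division algebra over $k$ and $E$ a finite dimensional $D$-bimodule. The following are equivalent.
\begin{itemize}
\item[a)] Some finite dimensional $k$-algebra has a simple module of type $(D,E)$ and of finite projective dimension.
\item[b)] Some finite dimensional $k$-algebra of finite global dimension has a simple module of type $(D,E)$ and of projective dimension at most two.
\item[c)] $E$ has no non-zero central element.
\end{itemize}
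\end{theorem}

This decides the first two conjectures over every field.

\begin{cor}\label{fields}
If $k$ is separably closed, the strong no loop conjecture holds for all finite dimensional $k$-algebras. Over any other field there is a finite dimensional algebra of finite global dimension having a simple module $S$ with $\Ext^1(S,S)\neq0$.
\end{cor}

The third conjecture fails even over algebraically closed fields.

\begin{theorem}\label{ext}
Over every field $k$ there is a finite dimensional algebra $\Ld$ with a one-dimensional module $S$ such that
\[\dim_k\Ext^i_{\Ld}(S,S)=\begin{cases}1&\text{for }i=0,1,2,\\0&\text{for }i\geq3.\end{cases}\]
\end{theorem}

A proof of the extension conjecture for elementary algebras was announced in the preprint \cite[Theorem 2]{Han13}. Theorem \ref{ext} shows that this statement is not correct.

The number two is optimal in both theorems, because $\Ext^2_{\Ld}(S,S)=0$ forces $\Ext^1_{\Ld}(S,S)=0$. Indeed, let $M$ be the largest quotient of the projective cover of $S$ having only $S$ as a composition factor, and choose an embedding $S\subset M$. Then $\Ext^1_{\Ld}(S,S)$ lies between $\Ext^1_{\Ld}(M,S)=0$ and $\Ext^2_{\Ld}(M/S,S)=0$ in an exact sequence. We do not determine the least global dimension of an algebra with a loop.

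Two of the steps towards Theorem \ref{main} are of independent interest.

\begin{prop}\label{central}
If a simple module $S$ over an Artin algebra $\Ld$ has finite projective or finite injective dimension, then $\Ext^1_{\Ld}(S,S)$ has no non-zero central element.
\end{prop}

The proof follows Lenzing's trace argument \cite{Len69}, with the filtration of an indecomposable projective used in \cite{Sko10} and the localization introduced in \cite{ILP11}. If $e\Ld e/eJ^2e$ splits over its radical, the proposition can be read off from \cite[Section 1]{ILP11}. For the general case we use a finer trace, defined only for nilpotent endomorphisms.

\begin{prop}\label{global}
Let $S$ be a simple module of finite projective dimension over a finite dimensional $k$-algebra $B$. Then there is a finite dimensional $k$-algebra $\Ld$ of finite global dimension with a simple module $S'$ such that $\pd_{\Ld}S'\leq\pd_BS$ and $\Ext^*_{\Ld}(S',S')\cong\Ext^*_B(S,S)$ as graded algebras.
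\end{prop}

The examples are obtained as follows. We start from an infinite dimensional algebra $U$ with a simple module $S$ of projective dimension two and of the prescribed type. We would like to divide $U$ by an ideal of finite codimension on which $\Tor^U_*(S,-)$ vanishes. Instead we find a bimodule with this vanishing property which maps to $U$ with finite dimensional kernel and cokernel, and we turn it into an ideal of a trivial extension of $U$. Finding the bimodule is a problem in semilinear algebra, solvable under condition c). For $D=E=k$ a weaker version of the problem is still solvable, and together with a tilting argument this gives Theorem \ref{ext}.

\begin{example}
Let $k=\mathbb{R}$, $D=\mathbb{C}$ and $E=\mathbb{C}\xi$ with $\xi z=\bar z\xi$. Theorem \ref{main} yields a real algebra of finite global dimension with a loop. After complexification the simple module splits into two, and the loop becomes an oriented cycle of length two. So there is no conflict with \cite{Len69,Igu90,ILP11}.
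\end{example}

Section 2 contains the proofs of the two propositions, which reduce Theorem \ref{main} to the construction of a simple module of projective dimension two. Section 3 carries out this construction and the one for Theorem \ref{ext}.

\section{The reduction to a construction problem}
\subsection{Traces of nilpotent endomorphisms}
Let $\Gamma$ be a local ring whose radical $V$ satisfies $V^2=0$, and put $D=\Gamma/V$. Let $[D,V]$ be the additive subgroup of $V$ generated by all $du-ud$ with $d\in D$, $u\in V$. A square matrix over $\Gamma$ is \textbf{adapted} if it is strictly upper triangular modulo $V$.

A nilpotent endomorphism $f$ of a free $\Gamma$-module of finite rank has an adapted matrix in some basis: triangularize over $D$ and lift the basis. Define $\tau(f)\in V/[D,V]$ as the class of the sum of the diagonal entries of this matrix.

\begin{lemma}\label{trace}
The class $\tau(f)$ is independent of the basis. It is additive on short exact sequences of free modules with compatible nilpotent endomorphisms.
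\end{lemma}
\begin{proof}
Let $\mathcal{B}$ be the group of invertible matrices that are upper triangular modulo $V$. If $f$ is adapted and $g\in\mathcal{B}$, then $h=g^{-1}f$ and $hg=g^{-1}fg$ are adapted, and
\[\tr(g^{-1}fg)-\tr(f)=\sum_{i,j}(h_{ij}g_{ji}-g_{ji}h_{ij}).\]
We have $h_{ij}\in V$ for $i\geq j$ and $g_{ji}\in V$ for $i<j$. Hence the sum lies in $[D,V]$.

Now let $g$ be any invertible matrix such that $f$ and $g^{-1}fg$ are adapted. Lifting the Bruhat decomposition over $D$, write $g=g_1pg_2$ with $g_1,g_2\in\mathcal{B}$ and a permutation matrix $p$. The matrices $f_1=g_1^{-1}fg_1$ and $p^{-1}f_1p=g_2(g^{-1}fg)g_2^{-1}$ have the same trace. By the first paragraph their traces are congruent to those of $f$ and $g^{-1}fg$ respectively.

For additivity, use an adapted basis of the submodule followed by lifts of an adapted basis of the quotient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
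By duality and Morita equivalence we may assume that $\Ld$ is basic with radical $J$ and that $S=e\Ld/eJ$ has finite injective dimension. The ring $\Gamma=\Ld/(\Ld(1-e)\Ld+J^2)$ is local with radical $V=eJe/eJ^2e$ and residue division ring $D=\End_{\Ld}(S)$.

Fix $a\in eJe$ and put $M_i=a^ie\Ld$, so that $M_n=0$ for some $n$. The horseshoe lemma gives projective resolutions $Q^0\supset Q^1\supset\dots\supset Q^n=0$ of the $M_i$ such that $Q^i/Q^{i+1}$ is the minimal resolution of $M_i/M_{i+1}$. Since $S$ has finite injective dimension, $e\Ld$ is a summand of only finitely many terms of $Q^0$.

By descending induction on $i$, lift left multiplication $a:M_i\to M_{i+1}$ to a chain map $Q^i\to Q^{i+1}$ extending the one already defined on $Q^{i+1}$. This is possible because in each degree $Q^{i+1}$ has a projective complement in $Q^i$. We obtain an endomorphism $f$ of $Q^0$ which lifts $a:e\Ld\to e\Ld$ and induces zero on each $Q^i/Q^{i+1}$.

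The augmented complex $Q^0\to e\Ld$ is split exact. Tensoring it with $\Gamma$ gives a bounded exact complex of free $\Gamma$-modules with a nilpotent endomorphism. By Lemma \ref{trace}, the alternating sum of the values of $\tau$ on its terms is zero, and $\tau$ vanishes on each term of $Q^0\otimes_{\Ld}\Gamma$. So it vanishes on the remaining term $\Gamma$, where it is the class of $a$. Thus $V=[D,V]$.

We have $\Ext^1_{\Ld}(S,S)=\Hom_{\Ld}(eJ,S)=\Hom(V_D,D_D)$, with bimodule structure $(d\xi d')(u)=d\xi(d'u)$. A central element is therefore a bimodule map $\xi:V\to D$. Its image is an ideal contained in $[D,D]$. As $D$ is finite dimensional over its centre, the reduced trace shows $[D,D]\neq D$. Hence $\xi=0$.
\end{proof}

We shall use condition c) in the following form.

\begin{lemma}\label{element}
Let $D$ be a finite dimensional division algebra over $k$ with centre $K$, and let $k(b)$ be the separable closure of $k$ in $K$. If a finite dimensional $D$-bimodule $V$ admits no non-zero bimodule map to $D$, then $u\mapsto bu-ub$ is an automorphism of the bimodule $V$.
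\end{lemma}
\begin{proof}
Otherwise the cokernel of this endomorphism has a simple quotient bimodule $V'$, on which $k(b)$ acts centrally. Since $K/k(b)$ is purely inseparable, the endomorphism $u\mapsto\lambda u-u\lambda$ of $V'$ is nilpotent for each $\lambda\in K$, hence zero. So $V'$ is a simple module over the simple algebra $D\otimes_KD^{\mathrm{op}}$. This gives $V'\cong D$, a contradiction.
\end{proof}

\subsection{Passing to finite global dimension}
We need two known results.
\begin{itemize}
\item[(A)] Every finite dimensional algebra is of the form $\End_C(P)$, where $C$ is a finite dimensional algebra of finite global dimension and $P$ is a finitely generated projective $C$-module (Auslander \cite{Aus71}).
\item[(HX)] Let $M$ be an object of an additive category and $X\to M'\to Y$ a kernel--cokernel pair with $M'\in\add M$. If every map $X\to M$ and every map $M\to Y$ factors through the given map to or from $M'$, then $\End(M\oplus X)$ and $\End(M\oplus Y)$ are derived equivalent via a tilting module (Hu, Xi \cite[Theorem 1.1]{HX11}).
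\end{itemize}
Recall also that tilting preserves finiteness of the global dimension \cite[Chapter III]{Hap88}.

\begin{proof}[Proof of Proposition \ref{global}]
We prove the dual statement, for injective dimensions. Choose $m$ larger than the injective dimension of $S$, and write $B=\End_C(P)$ as in (A). The minimal projective resolution of the $B$-module $X=\Hom_C(P,C)$, with its augmentation, arises by applying $\Hom_C(P,-)$ to a complex $\dots\to P_1\to P_0\to C$ with $P_i\in\add P$.

Let $\cC$ be the category of bounded cochain complexes of finitely generated projective $C$-modules. Its morphisms are chain maps, not homotopy classes. Modules are placed in degree $0$. Put
\[L_i=(P_{i-1}\to\dots\to P_0\to C)\quad\text{in degrees }0,\dots,i,\]
so that $L_0=C$. Let $Q_j=(C\xrightarrow{1}C)$ in degrees $j,j+1$, and let $Q=Q_0\oplus\dots\oplus Q_{m-1}$. For every $N\in\cC$,
\begin{equation}\label{disc}
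\Hom_{\cC}(Q_j,N)=\Hom_C(C,N^j),\qquad\Hom_{\cC}(N,Q_j)=\Hom_C(N^{j+1},C).
\end{equation}
In particular $\Hom_{\cC}(P,Q)=0$. Moreover $\Hom_{\cC}(P,L_i)$ is the syzygy $\Omega^iX$.

We claim that $\Ld_i=\End_{\cC}(P\oplus Q\oplus L_i)$ has finite global dimension for $0\leq i\leq m$. The algebra $\Ld_0$ is Morita equivalent to $\End_{\cC}(C\oplus Q)$. By \eqref{disc} this is a triangular matrix algebra with all diagonal entries $C$, so the claim holds for $i=0$.

For $i<m$, let $N$ be the complex with $N^j=L_i^j\oplus L_i^{j-1}$ and differential $(x,y)\mapsto(0,x)$. Then $N\in\add Q$, and $(x,y)\mapsto x+dy$ is a chain map $N\to L_i$. Together with the differential $P_i\to L_i^0$ it defines a degreewise split epimorphism $P_i\oplus N\to L_i$. Its kernel is $L_{i+1}$, up to the sign of the differential. We get a degreewise split exact sequence
\[0\to L_{i+1}\to P_i\oplus N\to L_i\to0.\]
It satisfies the hypotheses of (HX) for $M=P\oplus Q$. For maps to and from $Q$ this follows from \eqref{disc}. Maps $P\to L_i$ lift to $P_i$ because $\Hom_C(P,P_i)\to\Omega^iX$ is onto. A map $L_{i+1}\to P$ is just a map from $L_{i+1}^0=P_i$ to $P$, and so it extends to $P_i\oplus N$. The claim follows by induction.

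Let $\Ld=\Ld_m$ and let $\varepsilon\in\Ld$ be the projection onto $P$. Then $\varepsilon\Ld\varepsilon=B$ and $(1-\varepsilon)\Ld\varepsilon=\Omega^mX$. We have
\[\Ext^j_B(\Omega^mX,S)=\Ext^{j+m}_B(X,S)=0\qquad\text{for all }j\geq0,\]
where the case $j=0$ uses that $S$ is simple and the resolution minimal. Thus the $\Ld$-module $S'=\Hom_B(\Ld\varepsilon,S)$ satisfies $S'=S'\varepsilon=S$, and so it is simple. Furthermore, $\Hom_B(\Ld\varepsilon,-)$ takes a minimal injective resolution $I$ of $S$ to an injective resolution of $S'$. This bounds the injective dimension of $S'$. Finally, $\Hom_{\Ld}(S',\Hom_B(\Ld\varepsilon,I))=\Hom_B(S,I)$, so the exact functor $M\mapsto M\varepsilon$ induces an isomorphism of Yoneda algebras.
\end{proof}

\section{The construction of the algebras}
\subsection{Preliminaries on an infinite dimensional algebra}
Let $D$ be a finite dimensional division algebra over $k$ and $V\neq0$ a finite dimensional $D$-bimodule. Write $V^n$ for the $n$-th tensor power over $D$ and $H=\bigoplus_{n\geq0}V^n$ for the tensor algebra. Put $I=H_{\geq2}$, $R=D\oplus I$ and
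\[U=\begin{pmatrix}H&H\\I&R\end{pmatrix}\subset M_2(H).\]
This is a graded subalgebra, with $U_n=M_2(V^n)$ for $n\geq2$. For $D=V=k$ it is the Auslander order of the cusp $k[x^2,x^3]$, cf.\ \cite{BD11}. Let $e_1,e_2$ be the diagonal matrix units. The constant term of the upper left entry is a homomorphism $U\to D$. It makes $D$ a simple $U$-module $S$ with endomorphism ring $D$.

The row $e_1U=(H,H)$ has the projective submodules $(H_{\geq1},H_{\geq1})\cong V\otimes_De_1U$ and $(I,R)\cong e_2U$. Their sum is the kernel of $e_1U\to S$, and their intersection is $(I,I)\cong V^2\otimes_De_1U$. So $S$ has the projective resolution
\[\bP:\qquad V^2\otimes_De_1U\longrightarrow(V\otimes_De_1U)\oplus e_2U\longrightarrow e_1U.\]
Its differentials commute with left multiplication by $D$ and become zero under $\Hom_U(-,S)$. Hence, as $D$-bimodules,
\begin{equation}\label{extU}
\Ext^i_U(S,S)=\Hom(V^i_D,D_D)\quad\text{for }i\leq2,\qquad\Ext^i_U(S,S)=0\quad\text{for }i\geq3.
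\end{equation}

Call a left $U$-module $M$ \textbf{acyclic} if $\bP\otimes_UM$ is exact, that is, if $\Tor^U_i(S,M)=0$ for all $i\geq0$. If two terms of a short exact sequence are acyclic, so is the third. Since $Se_2=0$, the module $Ue_2$ is acyclic. Therefore so are the left ideals
\[F_n=Ue_2U_n=U_n\oplus e_1U_{n+1}\oplus U_{\geq n+2}\ \cong\ Ue_2\otimes_De_2U_n\qquad(n\geq2).\]

We shall assemble bimodules from the $F_n$. Only degrees $n\geq9$ will be used. A \textbf{twist} consists of the following data.
\begin{itemize}
\item[i)] Commutative $k$-algebras $\cO_9\subset\cO_{10}\subset\cdots$ with union $\cO$, and an algebra endomorphism $\sigma$ of $\cO$ with $\sigma(\cO_n)\subset\cO_{n+1}$.
\item[ii)] An $\cO_n$-module structure on the $k$-space $V^n$ for each $n\geq9$, such that
\begin{equation}\label{shift}
a(\lambda h)=\lambda(ah),\qquad(\lambda h)a=\sigma^i(\lambda)(ha)\qquad(\lambda\in\cO_n,\ h\in V^n,\ a\in V^i).
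\end{equation}
\item[iii)] A $\sigma$-semilinear endomorphism $\theta$ of $W=\cO^s$, for some $s$, such that $\theta(W_n)\subset W_{n+1}$ and $\pi\theta=\sigma\pi$. Here $W_n=\cO_n^s$, and $\pi:W\to\cO$ is the last coordinate.
\end{itemize}
We denote the last standard basis vector by $v$, and put $W'=\ker\pi$ and $W'_n=W'\cap W_n$. The condition $\pi\theta=\sigma\pi$ says that $\theta W'\subset W'$ and $\theta v-v\in W'$.

Given a twist, let $\cO_n$ act entrywise on $U_n$ and put
\[X=\bigoplus_{n\geq9}U_n\otimes_{\cO_n}W_n,\qquad a(h\otimes z)=ah\otimes z,\qquad(h\otimes z)a=ha\otimes\theta^iz\qquad(a\in M_2(V^i)).\]
By \eqref{shift}, $X$ is a graded bimodule over $M_2(H)$, hence over $U$. Its homogeneous components are finite dimensional. The map
\[\varphi:X\to U,\qquad h\otimes z\mapsto\pi(z)h,\]
is a bimodule map with image $U_{\geq9}$ and kernel $X'=\bigoplus_nU_n\otimes W'_n$. If $z$ belongs to a basis of $W_9$ and $n\geq9$, then $F_n\otimes z$ is a left $U$-submodule of $X$ isomorphic to $F_n$.

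We call $z$ a \textbf{traceless generator} of $W$ if $z,\theta z,\dots,\theta^{r-1}z$ is a basis of $W_9$ over $\cO_9$, where $r$ is the rank, and
\[\theta^rz\in\cO_9z+\cO_9\theta z+\dots+\cO_9\theta^{r-2}z.\]
Traceless generators of $W'$ are defined in the same way.

\begin{lemma}\label{lattice}
Let $z$ be a traceless generator of $W$, let $r$ be the rank of $W$, and let $n\geq9$. Then
\[L(z,n)=\bigoplus_{i=0}^{r-1}F_{n+i}\otimes\theta^iz\]
is a $U$-subbimodule of $X$ which is acyclic as a left module, and $X_{\geq n+r+1}\subset L(z,n)\subset X_{\geq n}$. The same holds with $W'$ and $X'$ in place of $W$ and $X$.
\end{lemma}
\begin{proof}
Everything follows from the description of the $F_n$, except for stability under right multiplication. Since $M_2(H)$ is generated by $M_2(D)$ and $M_2(V)$, it suffices to consider these. The former preserves each summand. The latter maps the $i$-th summand into the next one for $i<r-1$, and it maps the last summand into
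\[U_{\geq n+r}\otimes\theta^rz\ \subset\ \sum_{i\leq r-2}U_{\geq n+r}\otimes\theta^iz.\]
This lies in $L(z,n)$ because $U_{\geq n+r}\subset F_{n+i}$ for $i\leq r-2$.
\end{proof}

\begin{prop}\label{finite}
Consider a twist for which $W'$ has rank at most three and has a traceless generator $w$. Let $L$ be a $U$-subbimodule of $X$ with $X_{\geq16}\subset L\subset X_{\geq11}$. Then there are a finite dimensional $k$-algebra $B$ and a homomorphism $\eta:U\to B$ with the following properties.
\begin{itemize}
\item[a)] $\eta(U_{\geq20})=0$, and the homomorphism $U\to D$ factors through $\eta$.
\item[b)] In the derived category $\cD(U)$ of right $U$-modules there is a triangle
\[\bP\otimes_UL\longrightarrow\bP\xrightarrow{1\otimes\eta}\bP\otimes_UB\longrightarrow(\bP\otimes_UL)[1].\]
\end{itemize}
Moreover $S\otimes_UB\cong S$, by the map inverse to $1\otimes\eta$.
\end{prop}
\begin{proof}
The bimodule $L'=L(w,16)$ satisfies $X'_{\geq20}\subset L'\subset X'_{\geq16}$. Consider the acyclic left modules
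\[N=L'\oplus(F_{16}\otimes v),\qquad M=\bigoplus_zF_9\otimes z,\]
where $z$ runs through the standard basis of $W$. We have
\[X_{\geq20}\subset N\subset L\subset M,\qquad N\cap\ker\varphi=L'.\]
Thus $M/N$ is acyclic and finite dimensional. It is annihilated by $U_{\geq11}$, since $X$ starts in degree $9$. Define a bimodule
\[Y=\Hom_k(U/U_{\geq11},M/N),\qquad(aya')(u)=a\,y(a'u).\]
It is finite dimensional and annihilated by $U_{\geq11}$ on both sides. As a left module it is a direct sum of copies of $M/N$, so it is acyclic.

The formula $\psi(l)(u)=lu+N$ defines a bimodule map $\psi:L\to Y$. It vanishes on $L'$ and on $X_{\geq20}$, as these are subbimodules contained in $N$. Evaluation at $u=1$ shows that $\ker\psi\subset N$. Therefore the map
\[\iota=(\varphi,\psi):L\to U\ltimes Y\]
into the trivial extension of $U$ by $Y$ has kernel $L'$. Its image is a $U$-subbimodule. It is even an ideal: $Y^2=0$, and $\varphi(L)\subset U_{\geq11}$ annihilates $Y$ on both sides, so that $Y\iota(L)=0=\iota(L)Y$.

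Put $B=(U\ltimes Y)/\iota(L)$, and let $\eta$ be the canonical map. Since $\iota(X_{\geq20})=U_{\geq20}$, the algebra $B$ is finite dimensional and $\eta(U_{\geq20})=0$. The composite $U\ltimes Y\to U\to D$ vanishes on $\iota(L)$. This proves a). For b), tensor the exact sequence of bimodules
\[0\to L'\to L\to U\oplus Y\to B\to0\]
with $\bP$ and use that $L'$ and $Y$ are acyclic. Tensoring it with $S$ gives the last assertion, since $S\otimes_UY=0$ and $S\varphi(L)=0$.
\end{proof}

\subsection{The case without central elements}
Assume now that there is a central element $b\in D$ such that $u\mapsto bu-ub$ is bijective on $V$. Then $b\neq1$ because $V\neq0$.

\begin{lemma}\label{twist}
There is a twist with $s=3$ for which both $W$ and $W'$ have traceless generators.
\end{lemma}
\begin{proof}
Let $\cO_n$ be obtained from the polynomial ring $k[t_0,\dots,t_n]$ by inverting the elements $1-t_j$ for $j\leq n$ and $t_j-t_{j+1}$ for $j<n$. Put $\sigma(t_j)=t_{j+1}$. We let $t_j$ act on $V^n$ by inserting $b$:
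\[t_j(hh')=hbh'\qquad(h\in V^{n-j},\ h'\in V^j).\]
These operators are well defined because $b$ is central in $D$, and they commute. The operator $1-t_j$ inserts the central unit $1-b$. The operator $t_j-t_{j+1}$ applies the automorphism $u\mapsto ub-bu$ to one tensor factor. So both are bijective, and $V^n$ is an $\cO_n$-module. The identities \eqref{shift} hold for $\lambda=t_j$, hence for all $\lambda\in\cO_n$.

Let $w,w',v$ be the standard basis of $W=\cO^3$. Put $y=w+w'$ and $c=(t_0-t_1)/(1-t_0)$, which is a unit. Define a $\sigma$-semilinear map $\rho$ by
\[\rho w=w',\qquad\rho w'=t_2w,\qquad\rho v=cv+y.\]
Then $\theta=c^{-1}\rho$ satisfies iii). We claim that $w$ and $v$ are traceless generators of $W'$ and $W$. For $i\leq3$ the map $\theta^i$ is the product of $\rho^i$ with a unit of $\cO_9$, so we may check this for $\rho$ in place of $\theta$.

For $w$ it is clear, since $\rho^2w=t_2w$. Next, $\rho y=t_2w+w'$ and $\rho^2y=t_2w+t_3w'$. As $1-t_2$ is a unit, $v,y,\rho y$ is a basis of $W_9$. From $\sigma^2(c)=(t_2-t_3)/(1-t_2)$ we get
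\[\sigma^2(c)\,\rho y+\rho^2y=\frac{t_2(1-t_3)}{1-t_2}\,y.\]
Hence, modulo $\cO_9v+\cO_9\rho v=\cO_9v+\cO_9y$,
\[\rho^2v=\sigma(c)\rho v+\rho y\equiv\rho y,\qquad\rho^3v=\sigma^2(c)\rho^2v+\rho^2y\equiv0.\]
This proves the claim for $v$.
\end{proof}

No such twist exists with $\sigma=\mathrm{id}$. In that case $\theta$ would have trace $0$ on $W$ and on $W'$, but trace $1$ on $W/W'$.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly b) implies a), and a) implies c) by Proposition \ref{central}.

Assume c). If $E=0$, take the algebra $D$. Otherwise let $V=\Hom({}_DE,{}_DD)$, so that $E\cong\Hom(V_D,D_D)$ as bimodules. By c) there is no non-zero bimodule map $V\to D$. Lemma \ref{element} provides an element $b$ as above, and Lemma \ref{twist} provides a twist in which $v$ is a traceless generator of $W$.

Apply Proposition \ref{finite} to $L=L(v,11)$. By Lemma \ref{lattice} the complex $\bP\otimes_UL$ is exact. So $\bP\otimes_UB$ is a projective resolution of the simple $B$-module $S\otimes_UB=S$. Thus $\pd_BS\leq2$, and restriction along $\eta$ is an isomorphism $\Ext^*_B(S,S)\cong\Ext^*_U(S,S)$. By \eqref{extU} the $B$-module $S$ has type $(D,E)$. Now b) follows from Proposition \ref{global}.
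\end{proof}

\begin{proof}[Proof of Corollary \ref{fields}]
Let $k$ be separably closed, and let $S$ be a simple module of finite projective dimension and of type $(D,E)$. By Proposition \ref{central}, Lemma \ref{element} applies to $V=\Hom({}_DE,{}_DD)$. Here $b\in k$, so the zero map is an automorphism of $V$. Hence $E=0$.

If $k$ is not separably closed, choose a finite Galois extension $D/k$ with an automorphism $g\neq1$. The bimodule $E=D\xi$ with $\xi d=g(d)\xi$ has no non-zero central element, and Theorem \ref{main} applies.
\end{proof}

\subsection{The case $D=V=k$}
Now $H=k[x]$. We identify $x^j$ with the corresponding scalar matrix, which is central in $U$ for $j\geq2$. In terms of matrix units put $\alpha=xe_{11}$, $\beta=e_{12}$ and $\gamma=x^2e_{21}$. Then $\alpha^2=\beta\gamma$, and $\bP$ is the complex
\[e_1U\xrightarrow{\binom{\alpha}{-\gamma}}e_1U\oplus e_2U\xrightarrow{(\alpha\ \beta)}e_1U.\]
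By Proposition \ref{central} we cannot make $\bP\otimes_UL$ exact. We can, however, make it orthogonal to $S$.

\begin{lemma}\label{orth}
There is a homomorphism $\eta:U\to B$ to a finite dimensional algebra such that $\eta(U_{\geq20})=0$, the map $1\otimes\eta:S\to S\otimes_UB$ is bijective, and $1\otimes\eta$ induces isomorphisms
\[\Hom_{\cD(U)}(\bP\otimes_UB,S[i])\cong\Hom_{\cD(U)}(\bP,S[i])\qquad\text{for all }i.\]
\end{lemma}
\begin{proof}
Take $\cO_n=k$ and $\sigma=\mathrm{id}$. Let $\theta$ be multiplication by $t$ on $W=k[t]/(p)$, where
\[p=(t-1)(t^3+t+1)=t^4-t^3+t^2-1.\]
Put $v=1$ and $w=t-1$, and use $w,\theta w,\theta^2w,v$ as the standard basis. This is a twist. Since $\theta^3w=-\theta w-w$, the vector $w$ is a traceless generator of $W'$.

For $0\leq i\leq3$ consider the right submodule $L_i=(U_{11+i}\,e_2\otimes v)U$ of $X$. Its component of degree $n$ is $(U_{11+i}\,e_2U)_n\otimes\theta^{n-11-i}v$. As $\theta$ is invertible, any four consecutive vectors $\theta^jv$ form a basis of $W$. Hence $L_i\cong(e_2U)^2$, and the sum $L=L_0+\dots+L_3$ is direct. Since $U_{11+i}\,e_2U\supset U_{\geq13+i}$, we have $X_{\geq16}\subset L\subset X_{\geq11}$.

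We check that $L$ is stable under left multiplication by $M_2(k[x])$. Each $L_i$ is stable under $M_2(k)$, and $xL_i=L_{i+1}$ for $i<3$. For $h\in U_{11}e_2$ the relation $1=\theta^4-\theta^3+\theta^2$ gives
\[x^4h\otimes v=(h\otimes v)x^4-(xh\otimes v)x^3+(x^2h\otimes v)x^2\in L.\]
So $xL_3\subset L$ as well.

Now apply Proposition \ref{finite} to $L$. The terms of $\bP\otimes_UL$ are sums of copies of $e_1L$ and $e_2L$, so they lie in $\add e_2U$. As $\Hom_U(e_2U,S)=0$, the triangle in b) yields the required isomorphisms.
\end{proof}

Next we transfer the relevant $U$-modules to a finite dimensional algebra, in the manner of \cite{NRS04}. Let $C$ be the algebra with vertices $1,2,3,4$, arrows
\[\alpha_1,\zeta_1:1\to3,\qquad\alpha_2,\zeta_2:3\to4,\qquad\beta:1\to2,\qquad\gamma:2\to4,\]
and relations $\alpha_1\zeta_2=\zeta_1\alpha_2$ and $\alpha_1\alpha_2=\beta\gamma$. Paths are composed from left to right. Put $T_1=T_3=T_4=e_1U$ and $T_2=e_2U$. Then $T=\bigoplus T_i$ becomes a $C$-$U$-bimodule as follows. An arrow $i\to j$ acts as a map $T_j\to T_i$, namely $\zeta_1,\zeta_2$ as the identity, $\alpha_1,\alpha_2$ as left multiplication by $\alpha$, and $\beta,\gamma$ as left multiplication by the elements of the same name. The functor $\Phi=\Hom_U(T,-)$ from $U$-modules to $C$-modules is exact.

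\begin{lemma}\label{embed}
Let $M$ be a bounded complex of finite dimensional $U$-modules annihilated by $U_{\geq20}$. Then $\Phi$ induces isomorphisms $\Hom_{\cD(U)}(M,S[i])\cong\Hom_{\cD(C)}(\Phi M,\Phi S[i])$ for all $i$.
\end{lemma}
\begin{proof}
By adjunction it suffices to show that the counit $\Phi M\otimes^{\mathbf{L}}_CT\to M$ is an isomorphism. The composition factors of the terms of $M$ are simple $U_0$-modules, that is, $S$ or $S_2=e_2U/\gamma U$. So we may assume that $M$ is one of these two.

Let $C_i$ be the indecomposable projective $C$-module at $i$. The dimensions of $C_1,\dots,C_4$ are $7,2,3,1$. The module $\Phi S_2$ is the simple at $2$. The module $\Phi S$ is $C_1/(\alpha_1C+\beta C)$, with basis given by the trivial path, $\zeta_1$ and $\zeta_1\zeta_2$. Their projective resolutions are
\[C_4\xrightarrow{\gamma}C_2\qquad\text{and}\qquad C_4\xrightarrow{\binom{\alpha_2}{-\gamma}}C_3\oplus C_2\xrightarrow{(\alpha_1\ \beta)}C_1.\]
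Tensoring with $T$ gives the resolution $\gamma:e_1U\to e_2U$ of $S_2$ and the resolution $\bP$ of $S$. In both cases the counit is thus a non-zero map between one-dimensional modules.
\end{proof}

Take $B$ from Lemma \ref{orth}. The algebra $\bar U=U/x^{20}U$ is finite dimensional, and $B$ is a $\bar U$-$U$-bimodule. Hence $G=\Phi B$ is a $\bar U$-$C$-bimodule. Since $T$ is finitely generated projective over $U$, we have $M\otimes_{\bar U}G=\Phi(M\otimes_{\bar U}B)$ naturally in the $\bar U$-module $M$. Form the finite dimensional algebra
\[A=\begin{pmatrix}\bar U&G\\0&C\end{pmatrix}\]
with diagonal idempotents $f$ and $g$, where $fAf=\bar U$. We regard $\bar U$-modules and $C$-modules as $A$-modules through the two projections. Every $\bar U$-module $M$ gives a natural exact sequence of $A$-modules
\begin{equation}\label{glue}
0\to\Phi(M\otimes_{\bar U}B)\to M\otimes_{\bar U}fA\to M\to0.
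\end{equation}
Put $\tilde S=S\otimes_{\bar U}fA$. Then $\tilde Sf=S$ and $\tilde Sg=\Phi S$.

\begin{lemma}\label{brick}
For all $i$ we have $\Ext^i_A(\tilde S,\tilde S)\cong\Ext^i_U(S,S)$.
\end{lemma}
\begin{proof}
Projective $C$-modules are projective over $A$, because $gA=C$. Together with Lemma \ref{embed} this gives
\begin{equation}\label{corner}
\Hom_{\cD(A)}(\Phi N,\tilde S[i])=\Hom_{\cD(C)}(\Phi N,\Phi S[i])=\Hom_{\cD(U)}(N,S[i])
\end{equation}
for $N=S$ and for $N=\bP\otimes_UB$.

Apply \eqref{glue} termwise to the complex $M=\bP\otimes_U\bar U$. The middle term is a bounded complex of projective $A$-modules, and $\Hom_A(M\otimes_{\bar U}fA,\tilde S)=\Hom_U(\bP,S)$. By \eqref{corner}, restriction to the left term is therefore the map
\[\Hom_{\cD(U)}(\bP,S[i])\to\Hom_{\cD(U)}(\bP\otimes_UB,S[i])\]
that sends a chain map $\xi$ to $\xi\otimes_UB$. Here $S\otimes_UB$ is identified with $S$. Following this map by the isomorphism of Lemma \ref{orth} gives the identity, so it is bijective. Consequently
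\[\Hom_{\cD(A)}(M,\tilde S[i])=0\qquad\text{for all }i.\]

The element $x^{20}$ is a central non-zero-divisor of $U$ which annihilates $S$. So the homology $\Tor^U_j(S,\bar U)$ of $M$ is $S$ for $j=0,1$ and zero otherwise. The resulting triangle $S[1]\to M\to S\to S[2]$ shows that $\Ext^{i-2}_A(S,\tilde S)\cong\Ext^i_A(S,\tilde S)$ for all integers $i$. These groups vanish for negative $i$, hence for all $i$.

Now \eqref{glue} for the module $S$ gives $\Ext^i_A(\tilde S,\tilde S)\cong\Ext^i_A(\Phi S,\tilde S)$, and \eqref{corner} finishes the proof.
\end{proof}

The module $\tilde S$ has dimension four. We make it simple with a two-term tilting complex of Okuyama--Rickard type. Recall from \cite{Ric89} that a bounded complex $\Theta$ of finitely generated projective $A$-modules is tilting if it generates the homotopy category of such complexes as a thick subcategory and $\Hom(\Theta,\Theta[i])=0$ for $i\neq0$. In this case there is a triangle equivalence $\cD^b(A)\to\cD^b(\End\Theta)$ sending $\Theta$ to $\End\Theta$.

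\begin{proof}[Proof of Theorem \ref{ext}]
Choose $d:gA\to Q$ with $Q\in\add fA$ such that
\[d^*:\Hom_A(Q,fA)\to\Hom_A(gA,fA)=G\]
is a projective cover of left $\bar U$-modules. Let $Z$ be the complex $gA\xrightarrow{d}Q$ in degrees $-1,0$, and put $\Theta=fA\oplus Z$.

Since $d^*$ is onto, every map from $gA$ to a module in $\add fA$ factors through $d$. Hence $\Hom(\Theta,\Theta[1])=0$. Since $\Hom_A(fA,gA)=gAf=0$, we have $\Hom(\Theta,\Theta[-1])=0$. The other non-zero shifts give zero for degree reasons, and $\Theta$ generates $fA$ and $gA$. So $\Theta$ is a tilting complex.

Put $\Ld=\End\Theta$. The image of $\tilde S$ in $\cD^b(\Ld)$ has $i$-th cohomology $\Hom_{\cD(A)}(\Theta,\tilde S[i])$. For finitely generated projective $A$-modules $N$ we have naturally
\[\Hom_A(N,\tilde S)=S\otimes_{\bar U}\Hom_A(N,fA).\]
Thus the complex $\Hom_A(Z,\tilde S)$ has differential $S\otimes_{\bar U}d^*$. This map is bijective, because $S$ is simple and $d^*$ is a projective cover. On the other hand, $\Hom_A(fA,\tilde S)=S$ has dimension one.

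So the image of $\tilde S$ is a one-dimensional $\Ld$-module. Its self-extension groups are those of $\tilde S$. By Lemma \ref{brick} and \eqref{extU} they are one-dimensional in degrees $0,1,2$ and zero in all higher degrees.
\end{proof}

\end{document}
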